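\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\soft}{sp}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\title{Deterministic volume approximation in subexponential time\\ via Langevin dynamics with limited independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The volume of a polytope $K\subset\R^n$ given by $m$ inequalities can be approximated in randomized polynomial time. Deterministic algorithms that only test membership in a convex body need time $2^{\Omega(n)}$, and it has been open whether access to the inequalities removes this barrier. We show that it does. We give a deterministic algorithm that approximates $\vol(K)$ within $1\pm\eps$ in time $\exp(O(n^{3/4}\log^5(m/\eps)))$. A second algorithm approximates $\vol(K)^{1/n}$ within $1\pm\eps$ in quasi-polynomial time for every fixed $\eps$. We also give a deterministic quasi-polynomial approximation scheme for the partition function of any Ising model whose couplings have spectral width at most $1-\gamma$, with arbitrary external fields. Beyond width $1$ that problem is NP-hard.

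All three results follow from one theorem. For a log-concave density that is a Gaussian times a product of smooth functions of linear forms, the Langevin algorithm can be run with polylogarithmically many random bits. One step of the proof resembles the method by which Nelson and Nguy\~{\^e}n bounded sums indexed by graphs in their analysis of sparse subspace embeddings.
\end{abstract}

\section{Introduction}
Volume computation is a standard example of the power of randomness in algorithms. Computing the volume of a polytope exactly is \#P-hard \cite{DF88}. Dyer, Frieze and Kannan \cite{DFK91} showed that a random walk approximates the volume of any convex body in polynomial time, using only membership queries. In that model randomness cannot be dispensed with. A deterministic algorithm making $N$ queries cannot tell a ball from a body whose volume is smaller by a factor $2^n/N$ \cite{Ele86}, and for polynomial $N$ the factor is $(n/\log n)^{\Omega(n)}$ \cite{BF87}.

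These lower bounds say nothing about a polytope whose inequalities are written down. Derandomizing that case is a long-standing problem; see the survey \cite{LV18}. To our knowledge, no deterministic algorithm running in time $2^{o(n)}$ was known, even for polytopes with $O(n)$ facets and even with an error factor of $1.01^n$.

A factor $(1+\eps)^n$ can be achieved in time $(1/\eps)^{O(n)}$ \cite{DV13,Dad15}. In polynomial time one can achieve a factor $2^{O(m)}$ for $m$ facets \cite{BR24}, and the largest inscribed ellipsoid gives a factor $O(\log(1+m/n))^{n/2}$ by the inequalities of \cite{BP90,Bal91}. Approximation schemes are known for special families, such as truncated relaxations of the independent set polytope \cite{GS23,BeR24}. Pseudorandom generators for polytopes \cite{HKM12,OST19} give additive error, which does not help when the measure in question is exponentially small.

The Ising model shows a similar gap. Markov chains approximate its partition function in polynomial time whenever the eigenvalues of the coupling matrix lie in an interval of length bounded below $1$ \cite{BB19,EKZ22,AJKPV22}. For any greater length the problem is NP-hard \cite{GKK24}. The deterministic methods we know of, based on zeros of polynomials or on local simulation of Markov chains \cite{Bar16,BB21,FGWWY23}, need hypotheses of another kind, such as bounded absolute row sums. Those sums can exceed the operator norm by a factor $\sqrt n$. Random Gaussian couplings are treated in \cite{BHLLR25}.

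We reduce both problems to integrals of the following type. The symbol $\|\cdot\|$ means Euclidean norm for vectors and operator norm for matrices, and $\|\cdot\|_F$ is the Euclidean norm of the entries of a tensor.

\begin{definition}\label{def:pot}
A smooth convex function $\phi:\R\to\R$ is {\em tame} if $|\phi^{(r+2)}|\le r!\,\phi''$ everywhere, for all $r\ge1$. For $\Lambda\ge1$ and $R\ge2$, a {\em $(\Lambda,R)$-potential} is a function
$$U(x)=\frac12\|x\|^2+\sum_{i=1}^m\phi_i(\ip{a_i,x}),\qquad x\in\R^n,$$
where each $\phi_i$ is tame, $\|a_i\|\le\Lambda$, and $n,m,\Lambda,|\phi_i'(0)|,\sup\phi_i''$ are all at most $R$. A {\em test function} is a map $x\mapsto f(\ip{a,x})$ with $\|a\|\le\Lambda$, $f(0)=0$, $|f'(0)|\le R$, and $|f^{(r)}|\le R\cdot r!$ for all $r\ge2$.
\end{definition}

Tameness is an all-orders form of the generalized self-concordance of \cite{Bac10}. It is preserved when $\phi$ is multiplied by a positive constant.

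\paragraph{Our Main Contribution:} We show that $\log\int e^{-U}$ can be computed deterministically, with additive error $1/R$, in time $\exp(O(\Lambda^2\log^5R))$ (Theorem~\ref{thm:main}). The dimension, the number of terms and the condition number of $U$ enter the exponent only through their logarithms. From this we obtain a deterministic approximation scheme for volume that runs in time $2^{o(n)}$ on every polytope with polynomially many facets, together with the two quasi-polynomial algorithms in Figure~\ref{fig:bounds}. We do not obtain polynomial running time, and that question remains open for all three problems.

\subsection{Problem Statements and Bounds}

\begin{figure}[h]
\centering\small
\begin{tabular}{|l|l|l|}
\hline
problem & previous deterministic time & this work\\ \hline
volume & $m^{O(n)}$ (triangulation) & $\exp(O(n^{3/4}\log^5(m/\eps)))$\\ \hline
volume radius & $(1/\eps)^{O(n)}$ \cite{DV13,Dad15} & $\exp(O(\eps^{-4}\log^8(m/\eps)))$\\ \hline
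Ising partition function & $2^{O(n)}$ (enumeration) & $\exp(O(\gamma^{-3}\log^5(n/(\gamma\eps))))$\\ \hline
\end{tabular}
\caption{Worst-case running times, omitting factors polynomial in the input length.}\label{fig:bounds}
\end{figure}

Throughout, $0<\eps<1/2$ and logarithms are natural.

\paragraph{Volume:} Given $m$ rational inequalities defining a bounded, full-dimensional polytope $K\subset\R^n$, output $\vol(K)$ up to a factor $1\pm\eps$.

\paragraph{Volume Radius:} Given the same input, output $\vol(K)^{1/n}$ up to a factor $1\pm\eps$.

\paragraph{Ising Partition Function:} Given $h\in\R^n$ and a real symmetric $J$ with $\lambda_{\max}(J)-\lambda_{\min}(J)\le1-\gamma$, output $Z(J,h)=\sum_{x\in\{-1,1\}^n}\exp(x^TJx/2+\ip{h,x})$ up to a factor $1\pm\eps$.

\medskip
We state running times in the real RAM model, with unit cost for elementary functions, for the normal quantile function, and for evaluating $\phi_i$, $\phi_i'$ and $f$. The only long iteration we run is non-expansive, so rounding errors in it accumulate at most additively.

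\subsection{Our Construction and Techniques}
We run the Langevin algorithm for $U$ on pseudorandom noise and average over all seeds. The noise is a normalized sum of independent vectors, each of which has Gaussian coordinates with limited independence. This is the generator that Kane used for polynomial threshold functions \cite{Kan11}. What must be shown is that it fools a computation with polynomially many nonlinear layers.

One step in showing this resembles the analysis of OSNAP matrices by Nelson and Nguy\~{\^e}n \cite{NN12}. They write a high moment as a sum over graphs, with a row index at each vertex and an inner product of rows on each edge. They bound the contribution of one graph by eliminating vertices along a spanning tree. At each vertex one edge is summed using $\sum_iu_iu_i^T=I$, and the other edges are bounded by row norms. No factor of the dimension appears, so a crude count of graphs suffices. Since only moments of logarithmic order are used, limited independence suffices too.

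In our setting the $j$th derivative of the output with respect to the noise is a sum over rooted trees with $j$ leaves. (Such expansions of iterates are also used for first-order methods; see \cite{GJKP26}.) The squared Frobenius norm of one term is a sum of the kind above, for the graph obtained by gluing two copies of the tree along their leaves. We eliminate its vertices from the leaves upward. The identity $\sum_iu_iu_i^T=I$ is replaced by an energy inequality that holds along every trajectory. The resulting bound, $j!\,(18\Lambda)^j$, does not depend on $n$, on $m$, or on the number of steps.

It follows that the whole trajectory is close to a polynomial of logarithmic degree in any one summand of the noise. We use the Hermite expansion to find this polynomial, because Taylor polynomials involve traces that Frobenius norms do not control. The statement that the polynomial nearly obeys the Langevin recursion is then a statement about low moments, so it survives the passage to limited independence.

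For polytopes we replace each facet by a soft wall of thickness $\eta$. This changes the volume by a factor roughly $e^{\eta n}$, which is enough for the volume radius. To compute the volume itself we prove a geometric statement (Lemma~\ref{lem:disc}): most points of an isotropic polytope are the center of a disc of radius $r$ and codimension roughly $rn$ that lies inside the polytope. So near a typical point the walls need to be sharp in only about $\eta n$ directions. We integrate over those directions on a grid and over the others by Theorem~\ref{thm:main}. The two costs have exponents roughly $\eta n$ and $\eta^{-3}$, which balance at $\eta=n^{-1/4}$.

\section{Analysis}\label{sec:analysis}
In this section $U$ is a $(\Lambda,R)$-potential, $\pi$ is the probability measure proportional to $e^{-U}$, and $\poly$ stands for a quantity that is $R^{O(1)}$. We have $I\preceq\nabla^2U\preceq\beta I$ with $\beta=1+mR\Lambda^2$. Integration by parts gives $\E_\pi\ip{x,\nabla U(x)}=n$, and $\ip{x,\nabla U(x)}\ge\|x\|^2-\|x\|\,\|\nabla U(0)\|$. Hence $\E_\pi\|x\|^2\le\poly$.

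Given a step size $h\le1/(6\beta)$ and noise $\omega=(\omega_0,\dots,\omega_{T-1})\in\R^N$, where $N=nT$, the Langevin iterates are
\begin{equation}\label{eq:langevin}
x_0=0,\qquad x_{t+1}=\Psi(x_t)+\sqrt{2h}\,\omega_t,\qquad \Psi(x)=x-h\nabla U(x).
\end{equation}
The map $\Psi$ is $1$-Lipschitz. We use two standard facts.

\begin{fact}[\cite{DK19}]\label{fact:lmc}
If $\omega$ is standard Gaussian, then the Wasserstein distance from the law of $x_T$ to $\pi$ satisfies $W_2\le(1-h)^T(\E_\pi\|x\|^2)^{1/2}+2\beta\sqrt{hn}$.
\end{fact}

\begin{fact}[see \cite{Jan97}]\label{fact:hermite}
Let $F$ be a function of a standard Gaussian vector, smooth and with bounded derivatives of every positive order. Let $F_j$ be its Hermite component of degree $j$. Then
$$j!\sum_{l\ge j}\|F_l\|_{L^2}^2\le\E\|\nabla^jF\|_F^2,\qquad \|F_j\|_{L^p}\le p^{j/2}\|F_j\|_{L^2}\quad(p\ge2).$$
\end{fact}

We fix $1/h$ and $T$ to be powers of $R$, large enough that the distance in Fact~\ref{fact:lmc} is below any required power of $1/R$. Then $x_t$ is $\poly$-Lipschitz in $\omega$, and $\|x_t\|\le\poly\cdot(1+\|\omega\|)$. Every test function satisfies
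\begin{equation}\label{eq:flip}
|f(u)-f(u')|\le2R(1+|u|+|u'|)\,|u-u'|.
\end{equation}

The first lemma is the step that eliminates a vertex. It is a form of Schur's inequality for entrywise products.

\begin{lemma}\label{lem:vertex}
Let $P$ be a matrix with rows $p_l$, and let $q_l$ be vectors of norm at most $\theta$. The matrix with rows $p_l\otimes q_l$ has operator norm at most $\theta\|P\|$.
\end{lemma}
\begin{proof}
View a vector on which it acts as a matrix $W$. Then
$\sum_l(p_l^TWq_l)^2\le\theta^2\|PW\|_F^2\le\theta^2\|P\|^2\|W\|_F^2$.
\end{proof}

The second lemma is the energy inequality.

\begin{lemma}\label{lem:energy}
Let $B_t$ be matrices with $h\max(1,\|B_t\|^2)\le1/6$. Suppose $z_0=0$ and
$$z_{t+1}=z_t-h\big(z_t+B_t^T(B_tz_t+f_t)\big)+\sqrt{2h}\,e_t\qquad(0\le t<T).$$
Then both $\max_t\|z_t\|^2$ and $h\sum_{t<T}\|B_tz_t\|^2$ are at most $4h\sum_t\|f_t\|^2+6\sum_t\|e_t\|^2$.
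\end{lemma}
\begin{proof}
Drop the index $t$, and put $p=Bz$ and $d=z+B^T(p+f)$. Then
$$2\ip{z,d}\ge2\|z\|^2+\|p\|^2-\|f\|^2,\qquad h\|d\|^2\le\tfrac12(\|z\|^2+\|p\|^2+\|f\|^2).$$
So $\|z-hd\|^2\le(1-\frac{3h}2)\|z\|^2-\frac h2\|p\|^2+\frac{3h}2\|f\|^2$. Using $\|y+\sqrt{2h}\,e\|^2\le(1+h)(\|y\|^2+2\|e\|^2)$ and $h\le1/6$, we get
$$\|z_{t+1}\|^2+\tfrac h2\|B_tz_t\|^2\le\|z_t\|^2+2h\|f_t\|^2+3\|e_t\|^2 .$$
Now sum over $t$.
\end{proof}

\begin{lemma}\label{lem:trees}
If $\|a\|\le\Lambda$, then $\|\nabla_\omega^j\ip{a,x_t}\|_F\le j!\,(18\Lambda)^j$ for all $j\ge1$, all $t\le T$ and all $\omega$.
\end{lemma}
\begin{proof}
Fix $\omega$. Let $X_t^j$ be the $n\times N^j$ matrix $\nabla^j_\omega x_t/j!$. Write $\phi^{(r)}_{t,i}$ for $\phi_i^{(r)}(\ip{a_i,x_t})$. Let $B_t$ have rows $(\phi''_{t,i})^{1/2}a_i^T$, so that $\|B_t\|^2\le\beta$. Let $P^j$ be the matrix obtained by stacking $\sqrt h\,B_tX_t^j$ for $t<T$, and denote its rows by $P^j_{t,i}$. Put
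$$b_j=\Lambda\cdot\max\big(\|P^j\|,\ \max_t\|X_t^j\|\big).$$
Then $\|a^TX_t^j\|\le b_j$ whenever $\|a\|\le\Lambda$, so it suffices to prove $b_j\le(18\Lambda)^j$.

Let $\xi\in\R^{N^j}$ be a unit vector. Differentiating \eqref{eq:langevin} $j$ times shows that $z_t=X_t^j\xi$ satisfies the recursion of Lemma~\ref{lem:energy}. For $j=1$ we have $f_t=0$, and $e_t$ is the $t$th block of $\xi$. Hence $b_1\le\sqrt6\,\Lambda\le3\Lambda$.

For $j\ge2$ we have $e_t=0$. By Fa\`a di Bruno's formula, $\sqrt h\,(f_t)_i$ is the inner product of $\xi$ with
\begin{equation}\label{eq:faa}
\sum_{r\ge2}\ \sum_{\substack{j_1+\dots+j_r=j\\ j_1,\dots,j_r\ge1}}\frac{\phi_{t,i}^{(r+1)}}{r!\,\phi''_{t,i}}\ \Sym\Big(P^{j_1}_{t,i}\otimes a_i^TX_t^{j_2}\otimes\dots\otimes a_i^TX_t^{j_r}\Big).
\end{equation}
Here $\Sym$ is the orthogonal projection onto symmetric tensors. The fraction is read as $0$ when $\phi''_{t,i}=0$, in which case its numerator vanishes too. By tameness the fraction has absolute value at most $1/r\le1/2$.

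Fix $r$ and $j_1,\dots,j_r$, and regard the corresponding term of \eqref{eq:faa} as row $(t,i)$ of a matrix. By Lemma~\ref{lem:vertex}, this matrix has norm at most $\frac12(b_{j_1}/\Lambda)\,b_{j_2}\cdots b_{j_r}$. Lemma~\ref{lem:energy} therefore gives
$$b_j\le\sum_{r\ge2}\ \sum_{j_1+\dots+j_r=j}b_{j_1}\cdots b_{j_r}.$$
It follows that $b_j\le s_j(3\Lambda)^j$, where $s_j$ counts the plane rooted trees with $j$ leaves in which each internal vertex has at least two children. The partial sums $S_J=\sum_{j\le J}s_j6^{-j}$ satisfy $S_J\le\frac16+S_{J-1}^2/(1-S_{J-1})$. By induction $S_J\le1/4$, so $s_j\le6^j$.
\end{proof}

We can now replace one summand of the noise. Fix a test function and write $G(\omega)=f(\ip{a,x_T(\omega)})$.

\begin{lemma}\label{lem:swap}
Let $k\ge2$, $0<\delta\le1/(100\Lambda k)$ and $w\in\R^N$. Let $g\in\R^N$ be standard Gaussian, and let $Y\in\R^N$ have standard Gaussian coordinates that are $2k^2$-wise independent. Then
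$$|\E G(w+\delta Y)-\E G(w+\delta g)|\le\poly\cdot(1+\|w\|)\,2^{-k}.$$
\end{lemma}
\begin{proof}
Regard $x_t$ as a function of $y$, where $\omega=w+\delta y$. We consider two laws for $y$, that of $g$ and that of $Y$. A polynomial of degree at most $2k^2$ has the same expectation under both. Let $\tilde x_t$ be the sum of the Hermite components of $x_t$ of degree less than $k$, and let $\bar x_t=\E x_t(g)$.

Suppose $\|v\|\le\Lambda$, and set $\theta=18\Lambda\delta\sqrt k\le0.18/\sqrt k$. By Lemma~\ref{lem:trees} and Fact~\ref{fact:hermite}, for $1\le j\le k$ the part of $\ip{v,x_t}$ of degree at least $j$ has $L^2$ norm at most $\sqrt{j!}\,(18\Lambda\delta)^j\le\theta^j$. Taking $j=k$ and letting $v$ run over the coordinate vectors gives
\begin{equation}\label{eq:tail}
\|x_t-\tilde x_t\|_{L^2}\le\sqrt n\,2^{-k}\qquad\text{under the law of $g$.}
\end{equation}
The second part of Fact~\ref{fact:hermite} gives $\|\ip{v,\tilde x_t-\bar x_t}\|_{L^{2k}}\le\sum_{j\ge1}(\sqrt{2k}\,\theta)^j\le1/2$ under the law of $g$. The $2k$th power of $\ip{v,\tilde x_t-\bar x_t}$ is a polynomial of degree at most $2k^2$. Hence
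\begin{equation}\label{eq:small}
\E\ip{v,\tilde x_t-\bar x_t}^{2k}\le4^{-k}\qquad\text{under both laws.}
\end{equation}

Consider the residual $r_t=\tilde x_{t+1}-\Psi(\tilde x_t)-\sqrt{2h}\,\omega_t$. It equals $(\tilde x_{t+1}-x_{t+1})-(\Psi(\tilde x_t)-\Psi(x_t))$. So by \eqref{eq:tail}, $\|r_t\|_{L^2}\le2\sqrt n\,2^{-k}$ under the law of $g$.

Form $\hat r_t$ from $r_t$ by replacing each $\phi_i'$ with its Taylor polynomial of degree $k-1$ at the point $\ip{a_i,\bar x_t}$. Since $|\phi_i^{(k+1)}|/k!\le R$,
$$\|r_t-\hat r_t\|\le h\Lambda R\sum_i|\ip{a_i,\tilde x_t-\bar x_t}|^k .$$
By \eqref{eq:small}, the right side has $L^2$ norm at most $\poly\cdot2^{-k}$ under both laws. Also $\hat r_t$ is a polynomial in $y$ of degree at most $k^2$, so $\E\|\hat r_t\|^2$ is the same under both. Therefore $\|r_t\|_{L^2}\le\poly\cdot2^{-k}$ under both laws. As $\Psi$ is $1$-Lipschitz and $\tilde x_0=x_0$, we have $\|x_T-\tilde x_T\|\le\sum_t\|r_t\|$ pointwise. Thus $\|x_T-\tilde x_T\|_{L^2}\le\poly\cdot2^{-k}$ under both laws.

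The quantity $\E\|\tilde x_T\|^2$ is the same under both laws, and it is at most $\E\|x_T(g)\|^2\le\poly\cdot(1+\|w\|)^2$. By \eqref{eq:flip} and Cauchy--Schwarz, replacing $G$ by $f(\ip{a,\tilde x_T})$ changes either expectation by at most $\poly\cdot(1+\|w\|)2^{-k}$. Finally replace $f$ by its Taylor polynomial of degree $k-1$ at $\ip{a,\bar x_T}$. By \eqref{eq:small} this costs at most $R2^{-k}$ under either law. What remains is a polynomial of degree at most $k^2$, whose two expectations agree.
\end{proof}

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given a $(\Lambda,R)$-potential $U$ and a test function, computes $\E_\pi f(\ip{a,x})$ and $\log\int e^{-U}$ with additive error $1/R$ in time $\exp(O(\Lambda^2\log^5R))$.
\end{theorem}
\begin{proof}
By Fact~\ref{fact:lmc} and \eqref{eq:flip}, $\E G(g)$ is within $1/(3R)$ of $\E_\pi f(\ip{a,x})$. Let $k=\lceil C\log R\rceil$ for a large constant $C$, and let $M=\lceil(100\Lambda k)^2\rceil$. Put
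$$\omega=M^{-1/2}(Y_1+\dots+Y_M),$$
where the $Y_l$ are independent and each is as in Lemma~\ref{lem:swap}. Replace the $Y_l$ by standard Gaussian vectors one at a time, each time applying Lemma~\ref{lem:swap} conditionally on the other summands. This gives $|\E G(\omega)-\E G(g)|\le M\cdot\poly\cdot2^{-k}\le1/(3R)$.

To make the distribution finite, let $\Phi$ be the normal distribution function, and realize each coordinate of $Y_l$ as $\Phi^{-1}((z+\upsilon)/2^b)$. Here the $z$ are $2k^2$-wise independent and uniform in $\{0,\dots,2^b-1\}$, and the $\upsilon$ are fully independent and uniform in $[0,1]$. The algorithm uses $\Phi^{-1}((z+\frac12)/2^b)$ instead. The mean square error per coordinate is $2^{-\Omega(b)}$, because $\Phi^{-1}$ has slope $O(2^{b/2})$ outside a set of measure $2^{-b/2}$, and the Gaussian tails make that set negligible. By \eqref{eq:flip} and the Lipschitz bound on $x_T$, some $b=O(\log R)$ changes $\E G$ by at most $1/(3R)$.

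Take $2^b\ge N$, and generate the $z$ for each $Y_l$ as the values of a random polynomial of degree less than $2k^2$ over the field with $2^b$ elements. The total seed length is $2k^2bM=O(\Lambda^2\log^5R)$. The algorithm averages $G$ over all seeds.

For the integral, let $D(x)=\sum_i(\phi_i(\ip{a_i,x})-\phi_i(0))$, which is a sum of $m$ test functions. For $0\le\tau\le1$, let $\E_\tau$ be expectation with respect to the $(\Lambda,R)$-potential $\frac12\|x\|^2+\tau\sum_i\phi_i(\ip{a_i,x})$. Then
$$\log\int e^{-U}=\frac n2\log(2\pi)-\sum_i\phi_i(0)-\int_0^1\E_\tau D\,d\tau .$$
The derivative of the integrand is $-\mathrm{Var}_\tau D$. By the Poincar\'e inequality for $1$-strongly convex potentials, this variance is at most $\E_\tau\|\nabla D\|^2\le\poly$. So a Riemann sum with $\poly$ terms suffices. We evaluate each term by the first part, with $R$ replaced by a power of $R$.
\end{proof}

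\section{Applications}\label{sec:apps}
All our potentials are built from the softplus function $\soft(u)=\log(1+e^u)$. We write $L(u)=e^{-\soft(-u)}=1/(1+e^{-u})$ for the logistic function, and $B$ for the Euclidean unit ball.

\begin{lemma}\label{lem:soft}
For all $r\ge1$ we have $|\soft^{(r+2)}|\le9\,r!\soft''$. Hence $t\mapsto H\soft(b+t/9)$ is tame for all $H>0$ and $b\in\R$, and its first two derivatives are at most $H$.
\end{lemma}
\begin{proof}
We have $\soft''(u)=1/(4\cosh^2(u/2))$. For real $u$ and complex $|z|\le1$,
$$\left|\frac{\cosh((u+z)/2)}{\cosh(u/2)}\right|=|\cosh(z/2)+\tanh(u/2)\sinh(z/2)|\ge2-\sqrt e>\frac13 .$$
Apply Cauchy's estimate to $\soft''$ on the unit disc about $u$.
\end{proof}

\subsection{Volume}
Write $K=\{x:s_i(x)\ge0\text{ for all }i\}$, where $s_i(x)=b_i-\ip{a_i,x}$ and $\|a_i\|=1$. Note that $m>n$. We need three published facts.

\begin{fact}\label{fact:convex}
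\begin{enumerate}
\item[(a)] A convex body in $\R^n$ whose uniform measure has mean $0$ and covariance $I$ contains $B$ and is contained in $(n+1)B$ \cite{KLS95}.
\item[(b)] There is an absolute constant $C$ such that every log-concave probability density on $\R^j$ with covariance $I$ is at most $C^j$ \cite{KL25}.
\item[(c)] If $x$ is a log-concave random vector and $u\ge1$, then $\|x\|\le Cu\,\E\|x\|$ with probability at least $1-e^{-u}$ \cite{Bor74}.
\end{enumerate}
\end{fact}

Fix a small absolute constant $c>0$, whose value is determined in the proof of Theorem~\ref{thm:volume}. Call $K$ {\em round} if $cB\subset K\subset(n/c)B$ and a uniform point $x\in K$ has covariance at least $cI$ and $\E\|x\|^2\le n/c$. Marginals of log-concave measures are log-concave. So by Fact~\ref{fact:convex}(b) there is a constant $C_1\ge1$ such that a round $K$ satisfies
\begin{equation}\label{eq:slice}
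\vol_{n-j}(K\cap E)\le w_j:=C_1^j\vol(K)\qquad\text{for every affine subspace $E$ of codimension $j$.}
\end{equation}
The $0$-dimensional volume of a point is $1$.

For a polytope $P$ and $x\in P$, let $t_r(x;P)$ be the least codimension, relative to the affine hull of $P$, of a linear subspace $E$ with $x+r(B\cap E)\subset P$.

\begin{lemma}\label{lem:disc}
Let $K$ be round with at most $m$ facets, and let $\alpha=1/(2+\log m)$. There is an absolute constant $A$ such that, for every $r\ge0$, a uniform point $x\in K$ satisfies $\E\exp(\alpha\,t_r(x;K))\le e^{Arn}$.
\end{lemma}
\begin{proof}
Let $\rho=1/(2\pi eC_1)$, and choose an absolute constant $A\ge(emC_1)^\alpha/\rho$. We prove the following by induction on $d$. If $P\subset K$ is a polytope of dimension $d=n-j$ with at most $m$ facets, then for all $r\ge0$
\begin{equation}\label{eq:induct}
\int_Pe^{\alpha t_r(x;P)}\,dx\le e^{Arn}|P|^{1-\alpha}w_j^\alpha ,
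\end{equation}
where $|P|$ is the $d$-dimensional volume. The lemma is the case $P=K$. If $d=0$ or $r=0$, then $t_r=0$ and \eqref{eq:induct} follows from \eqref{eq:slice}. Otherwise we work inside the affine hull of $P$ and distinguish two cases.

{\em Case 1: the inradius of $P$ is at most $\rho$.} By Fact~\ref{fact:convex}(a), there is a unit vector $\theta$ such that $\ip{\theta,x}$ has standard deviation at most $\rho$ for $x$ uniform in $P$. Let $q$ be its density and $\mu$ its mean. By H\"older's inequality and then Cauchy--Schwarz,
$$\int q^{1-\alpha}\le\Big(\int q^{1/2}\Big)^{2\alpha}\le\Big(\int q(s)\big(1+\tfrac{(s-\mu)^2}{\rho^2}\big)ds\cdot\int\frac{ds}{1+(s-\mu)^2/\rho^2}\Big)^{\alpha}\le(2\pi\rho)^\alpha .$$
The slice $P^s=P\cap\{\ip{\theta,x}=s\}$ has volume $|P|q(s)$ and at most $m$ facets. For $x\in P^s$ we have $t_r(x;P)\le1+t_r(x;P^s)$. By induction the left side of \eqref{eq:induct} is at most
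$$e^\alpha\int e^{Arn}(|P|q(s))^{1-\alpha}(C_1w_j)^\alpha\,ds\le(2\pi e\rho C_1)^\alpha\,e^{Arn}|P|^{1-\alpha}w_j^\alpha .$$
The first factor on the right equals $1$.

{\em Case 2: the inradius $\rho_P$ exceeds $\rho$.} Let $P_u$ be obtained from $P$ by moving every facet inward by $u$, and let $F_{i,u}$ be the facets of $P_u$. Put $u_*=\min(r,\rho_P-\rho)$. Since $P_u+uB\subset P$, for $u\le u_*$ we have
$$t_r(x;P)\le t_{r-u}(x;P_u)\ \ \text{on }P_u,\qquad t_r(x;P)\le1+t_{r-u}(x;F_{i,u})\ \ \text{on }F_{i,u}.$$
Either $u_*=r$ or $P_{u_*}$ falls under Case 1. So $P_{u_*}$ contributes at most $e^{A(r-u_*)n}|P|^{1-\alpha}w_j^\alpha$ to the left side of \eqref{eq:induct}.

For $u\le u_*$ the polytope $P_u$ has inradius at least $\rho$, so its surface area is at most $n|P_u|/\rho\le n|P|/\rho$. By concavity,
$$\sum_i|F_{i,u}|^{1-\alpha}\le m^\alpha\Big(\sum_i|F_{i,u}|\Big)^{1-\alpha}\le m^\alpha\,\frac n\rho\,|P|^{1-\alpha}.$$
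Apply the coarea formula to the distance from the boundary of $P$, and use the induction hypothesis on each $F_{i,u}$. The set $P\setminus P_{u_*}$ then contributes at most
$$\int_0^{u_*}e^\alpha\sum_ie^{A(r-u)n}|F_{i,u}|^{1-\alpha}(C_1w_j)^\alpha\,du\le|P|^{1-\alpha}w_j^\alpha\int_0^{u_*}An\,e^{A(r-u)n}\,du .$$
The last integral is $e^{Arn}-e^{A(r-u_*)n}$. Adding the two contributions gives \eqref{eq:induct}.
\end{proof}

The algorithm will not find the disc of Lemma~\ref{lem:disc}. It will collect nearby facets greedily, and the next lemma shows that this loses only logarithmic factors.

\begin{lemma}\label{lem:greedy}
Let $V_0\subset\R^n$ be a subspace of dimension $t_0$, and let $0<\sigma_*\le1/2$. Let $v_1,\dots,v_t$ be unit vectors, and let $\sigma_l$ be the distance from $v_l$ to the span of $v_1,\dots,v_{l-1}$. If $\sigma_l\ge\sigma_*$ and $\dist(v_l,V_0)\le\sigma_l/8$ for all $l$, then $t=O(t_0\log^2(n/\sigma_*))$.
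\end{lemma}
\begin{proof}
Split the indices into $O(\log(1/\sigma_*))$ groups on each of which $\sigma<\sigma_l\le2\sigma$ for some $\sigma\in[\sigma_*/2,1]$. Consider a nonempty group of size $q\ge2t_0$, and the matrix formed by its vectors. The product of its $q$ singular values is at least $\sigma^q$, by Gram--Schmidt. Each singular value is at most $\sqrt q\le\sqrt n$.

The matrix is within squared Frobenius distance $q\sigma^2/16$ of a matrix of rank at most $t_0$. So the squares of its $q-t_0$ smallest singular values sum to at most $q\sigma^2/16$, and the geometric mean of those singular values is at most $\sigma/2$. Hence $\sigma^q\le n^{t_0/2}(\sigma/2)^{q-t_0}$, that is, $q\le t_0(1+\log_2(\sqrt n/\sigma))$.
\end{proof}

\begin{lemma}\label{lem:round}
Let $K$ be round, and let $q(x)$ be one of $1$, $x_j$, $x_jx_k$. Then $\int_Kq$ can be computed deterministically with additive error $\eps\vol(K)$ in time $\exp(O(n^{3/4}\log^5(m/\eps)))$.
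\end{lemma}
\begin{proof}
It suffices to achieve error $O(\eps n^3)\vol(K)$ and then rescale $\eps$. For a sufficiently large constant $C$, put
$$\eta=\tfrac12n^{-1/4},\qquad H=Cm/\eps,\qquad\sigma_*=(\eps/m)^2,\qquad\ell=\log\big((n+1)mH/\eps\big)=O(\log(m/\eps)).$$

{\em A partition of unity.} For each $x\in\R^n$ consider the following random process. It is used only to define weights, and the algorithm does not sample it. Start with the subspace $V=\{0\}$.
\begin{enumerate}
\item Test the constraints $i=1,\dots,m$ in turn. Constraint $i$ passes with probability $L(s_i(x)/(\eta\sigma_i))^H$, where $\sigma_i=\max(\dist(a_i,V),\sigma_*)$. If it fails and $\dist(a_i,V)<\sigma_*$, abort. If it fails otherwise, add $a_i$ to $V$ and begin a new sweep from $i=1$. After a sweep with no failure, go to step 2.
\item Test each coordinate $j\in[n]$ once. It passes with probability $(1-\eta)e^{-\eta x_j^2}$. If it fails, add the basis vector $e_j$ to $V$.
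\end{enumerate}
There are at most $n+1$ sweeps. A {\em transcript} $\tau$ of a run that does not abort is its list of failures. It determines the final subspace $V_\tau$ and all the numbers $\sigma_i$ used in the run, independently of $x$. Its probability $p_\tau(x)$ is the product of the probabilities of the individual outcomes.

Let $t=C'\eta n\ell^4$ for a large constant $C'$, and let $p(x)\le1$ be the sum of $p_\tau(x)$ over transcripts with at most $t$ failures. We claim that
\begin{equation}\label{eq:l1}
\int_{\R^n}|p-1_K|=O(\eps)\vol(K).
\end{equation}

{\em Points outside $K$.} Suppose $x$ lies on the boundary of $(1+u)K$ with $u>0$. Some constraint has $s_i(x)=-ub_i\le-cu$. Since $L(s)\le e^{s/2}/2$ and $\eta\sigma_i\le1$, this constraint passes a given test with probability at most $2^{-H}e^{-cHu/2}$. It must pass at least once, so $p(x)\le(n+1)2^{-H}e^{-cHu/2}\le\eps e^{-2nu}$. Therefore
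$$\int_{\R^n\setminus K}p\le\eps\vol(K)\int_0^\infty n(1+u)^{n-1}e^{-2nu}\,du\le\eps\vol(K).$$

{\em Points in $K$.} Let $x$ be uniform in $K$. We have $1-L(u)^H\le He^{-u}$, and step 1 makes at most $(n+1)m$ tests. So with probability at least $1-\eps$, every failure in step 1 has
\begin{equation}\label{eq:near}
s_i(x)\le\eta\ell\sigma_i .
\end{equation}
On this event an abort requires $s_i(x)\le\eta\ell\sigma_*$ for some $i$. Such an $x$ lies outside $(1-\eta\ell\sigma_*/c)K$, which has probability at most $n\eta\ell\sigma_*/c=O(\eps)$.

Apply Lemma~\ref{lem:disc} with $r=8\eta\ell$, together with Markov's inequality. With probability at least $1-\eps$ there is a subspace $V_0$ of dimension $O(\eta n\ell^2)$ with $x+r(B\cap V_0^\perp)\subset K$. This inclusion implies $s_i(x)\ge r\dist(a_i,V_0)$ for all $i$. By \eqref{eq:near}, every failure in step 1 then has $\dist(a_i,V_0)\le\sigma_i/8$. Lemma~\ref{lem:greedy} bounds the number of these failures by $O(\eta n\ell^4)$.

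By Fact~\ref{fact:convex}(c), $\|x\|^2=O(n\ell^2)$ with probability at least $1-\eps$. Given such an $x$, the failures in step 2 are independent and their expected number is at most $\eta(n+\|x\|^2)$. By a Chernoff bound there are $O(\eta n\ell^2)$ of them with probability at least $1-\eps$. Thus $\E(1-p(x))=O(\eps)$, which proves \eqref{eq:l1}.

{\em Integrating one transcript.} Fix $\tau$. Let $W$ be the span of $V_\tau$ and the at most two basis vectors on which $q$ depends. Write $x=y+z$ with $y\in W$ and $z\in W^\perp$. The polynomial $q$, and every factor of $p_\tau$ that comes from a failure, depend only on $y$. Since $z_j=0$ for each failed coordinate $j$, the factors from coordinates that pass multiply to $e^{-\eta\|z\|^2}$ times a function of $y$.

Each remaining factor has the form $\exp(-H\soft(-s_i(y+z)/(\eta\sigma_i)))$. The subspace $V$ only grows during the run, so the projection of $a_i$ on $W^\perp$ has norm at most $\sigma_i$. Rescale $z$ by $\sqrt{2\eta}$ and use Lemma~\ref{lem:soft}. Then
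$$g_\tau(y)=\int_{W^\perp}p_\tau(y+z)\,dz$$
is an explicit factor times $\int e^{-U}$, where $U$ is a $(\Lambda,R)$-potential with $\Lambda=O(\eta^{-3/2})$ and $R=(m/\eps)^{O(1)}$. By Theorem~\ref{thm:main} we can compute $g_\tau(y)$ within a factor $1\pm\eps$ in time $\exp(O(\eta^{-3}\ell^5))$.

Restrict $y$ to the cube $Q_\tau=[-n/c,n/c]^{\dim W}$ in an orthonormal basis of $W$. This discards no point of $K$, so \eqref{eq:l1} still holds for the restricted sum. Also $|q|=O(n^3)$ on $Q_\tau$ and on $K$. Hence $\sum_\tau\int_{Q_\tau}q\,g_\tau$ is within $O(\eps n^3)\vol(K)$ of $\int_Kq$.

The derivatives of $\log L(u)^H$ and $\log(1-L(u)^H)$ are at most $H$ and $1$ in absolute value. The failure probabilities in step 2 are at least $\eta$. It follows that $\log g_\tau$ is $(m/\eps)^{O(1)}$-Lipschitz on $Q_\tau$. So there is a grid of mesh $(\eps/m)^{O(1)}$ on whose cells $g_\tau$ varies by a factor at most $1+\eps$ and $q$ varies by at most $\eps$. The Riemann sums on these grids have total error $O(\eps n^3)\vol(K)$.

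There are at most $(m+n+1)^t$ transcripts, and $\dim W\le t+2$. So the total number of grid points is $\exp(O(t\ell))=\exp(O(\eta n\ell^5))$. Both $\eta n$ and $\eta^{-3}$ are $O(n^{3/4})$.
\end{proof}

It remains to make $K$ round. We do so by growing it gradually, as randomized volume algorithms do \cite{KLS97}.

\begin{theorem}\label{thm:volume}
There is a deterministic algorithm that approximates the volume of a polytope in $\R^n$ with $m$ facets within $1\pm\eps$, in time $\exp(O(n^{3/4}\log^5(m/\eps)))$ times a polynomial in the input length.
\end{theorem}
\begin{proof}
By linear programming, find a cube $x_0+Q\subset K$, with $Q$ centered at $0$, whose side length has polynomially many bits. Let $K_j=K\cap(x_0+(1+1/n)^jQ)$. Then $K_0$ is a cube, $K_j=K$ for some polynomially large $j$, and each $K_j$ has at most $3m$ facets. By convexity $K_{j+1}-x_0\subset(1+1/n)(K_j-x_0)$, so $\vol(K_{j+1})\le e\vol(K_j)$.

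Suppose we have affine coordinates in which $K_j$ is round, as we do for $j=0$. Use Lemma~\ref{lem:round} with inverse polynomial accuracy to estimate the mean and covariance of $K_j$. This gives new coordinates in which the mean has norm at most $1/10$ and the covariance lies between $I/2$ and $2I$. We claim that $K_{j+1}$ is round in these coordinates.

By Fact~\ref{fact:convex}(a), $K_{j+1}\supset K_j\supset B/2$. Fix a unit vector $\theta$, and let $\sigma$ and $\sigma'$ be the standard deviations of $\ip{\theta,x}$ on $K_j$ and $K_{j+1}$. The uniform measure on $K_j$ is at most $e$ times that on $K_{j+1}$. So $\sigma^2\le e\sigma'^2$, and the two means of $\ip{\theta,x}$ differ by at most $\sqrt e\,\sigma'$. By Fact~\ref{fact:convex}(b), the density of $\ip{\theta,x}$ is $O(1/\sigma')$ on $K_{j+1}$, and therefore also on $K_j$. This forces $\sigma=\Omega(\sigma')$. Thus $K_{j+1}$ has covariance between two constant multiples of $I$ and mean of norm $O(1)$. By Fact~\ref{fact:convex}(a) it lies in a ball of radius $O(n)$. None of these constants depends on $j$ or on $c$, so the claim holds once $c$ is small enough.

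When $K_j=K$, apply Lemma~\ref{lem:round} with $q=1$ and multiply by the Jacobian of the change of coordinates.
\end{proof}

\subsection{Volume Radius}
If a factor $(1+\eps)^n$ is acceptable, no directions need to be treated on a grid.

\begin{theorem}\label{thm:radius}
There is a deterministic algorithm that approximates $\vol(K)^{1/n}$ within $1\pm\eps$, for a polytope $K\subset\R^n$ with $m$ facets, in time $\exp(O(\eps^{-4}\log^8(m/\eps)))$ times a polynomial in the input length.
\end{theorem}
\begin{proof}
It suffices to find $\vol(K)$ within a factor $e^{O(\eps n)}$. Let $\ell=\log(2mn)$. If $\eps n<\ell$, exact computation by triangulation takes $m^{O(n)}=\exp(O(\ell^2/\eps))$ operations. So assume $\eps n\ge\ell$.

Compute an inscribed ellipsoid with at least $0.9$ times the largest possible volume \cite{KT93}, and choose coordinates in which it is $B$. Then $K=\{x:\ip{a_i,x}\le1\text{ for all }i\}$ with $\|a_i\|\le1$. The semi-axes $\zeta_j$ of the largest inscribed ellipsoid lie in $[1/2,2]$. Indeed, the ellipsoid with the average center and the average semi-axes $(1+\zeta_j)/2$ is also inscribed. Hence $\prod_j\frac{1+\zeta_j}{2\sqrt{\zeta_j}}\le0.9^{-1/2}$, and every factor of this product is at least $1$.

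We first cover $K$ by a few balls. Work temporarily in coordinates in which the largest inscribed ellipsoid is the unit ball. John's theorem \cite{Joh48} gives $K\subset nB$. It also gives at most $m$ unit facet normals $u_i$ and weights $c_i>0$ with $\sum c_iu_iu_i^T=I$, $\sum c_iu_i=0$, and $\ip{u_i,x}\le1$ on $K$. Then $\sum c_i=n$. For $x\in K$ we get $x=\sum c_i\ip{u_i,x}u_i$ and $\sum c_i|\ip{u_i,x}|\le2n$, so $x$ is a convex combination of the points $\pm2nu_i$. Averaging $t$ independent samples from this combination shows that $K$ is covered by $(2m)^t$ balls of radius $2n/\sqrt t$. This is Maurey's argument \cite{Pis81}.

Take $t=\lceil\eps n/\ell\rceil$ and return to our coordinates. Then $K\subset4nB$, and $K$ is covered by at most $e^{2\eps n}$ balls of squared radius $16n^2/t\le16n\ell/\eps$, with centers in $8nB$.

Now put $\eta=\eps/\ell$ and $\lambda=\eps^2/\ell$, and define
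$$w(x)=\prod_{i=1}^mL\Big(\frac{1-\ip{a_i,x}}\eta\Big)^n,\qquad I(v)=\int w(x)\,e^{-\lambda\|x-v\|^2/2}\,dx .$$
On the boundary of $(1+u)K$ we have $w\le e^{-nu/\eta}$. So for every $v$,
$$I(v)\le\vol(K)\Big(1+\int_0^\infty ne^{nu-nu/\eta}\,du\Big)\le2\vol(K).$$
On $(1-\eps)K$ we have $w\ge1-mne^{-\ell}=1/2$. One ball of the cover contains at least an $e^{-2\eps n}$ fraction of $(1-\eps)K$, and its center $v$ satisfies $I(v)\ge\frac12(1-\eps)^ne^{-10\eps n}\vol(K)$. It therefore suffices to maximize $\log I$ over $8nB$ with additive error $O(1)$.

Substitute $x=v+z/\sqrt\lambda$. By Lemma~\ref{lem:soft}, the integrand of $I(v)$ is $e^{-U(z)}$ for a $(\Lambda,R)$-potential with $\Lambda=O(\ell^{3/2}/\eps^2)$ and $R=(m/\eps)^{O(1)}$. The function $\log I$ is concave by Pr\'ekopa's theorem. Its gradient is $\sqrt\lambda\,\E_\pi z$, which has norm $R^{O(1)}$. Theorem~\ref{thm:main} computes the value and the gradient to any inverse polynomial accuracy. So $R^{O(1)}$ steps of projected gradient ascent suffice, each taking time $\exp(O(\Lambda^2\log^5R))$.
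\end{proof}

\subsection{Ising Partition Function}
We use the Gaussian integral representation of the model. Its log-concavity under the spectral condition is the observation of Bauerschmidt and Bodineau \cite{BB19}.

\begin{theorem}\label{thm:ising}
Let $0<\gamma<1$. There is a deterministic algorithm that, given any $h\in\R^n$ and any real symmetric $J$ with $\lambda_{\max}(J)-\lambda_{\min}(J)\le1-\gamma$, approximates $Z(J,h)$ within $1\pm\eps$ in time $\exp(O(\gamma^{-3}\log^5(n/(\gamma\eps))))$ times a polynomial in the input length.
\end{theorem}
\begin{proof}
Adding a multiple of $I$ to $J$ changes $Z$ by a known factor. So we may assume $J=VV^T$ with $\|V\|^2\le1-\gamma$. Let $v_i$ be the rows of $V$. For a standard Gaussian vector $g$,
$$Z(J,h)=2^n\,\E\prod_i\cosh(\ip{v_i,g}+h_i)=\frac{2^n}{(2\pi)^{n/2}}\int\exp\Big(-\tfrac12g^TQg-\sum_i\psi_i(\ip{v_i,g})\Big)dg ,$$
where
$$Q=I-(1+\gamma/2)V^TV\succeq(\gamma/2)I,\qquad\psi_i(u)=(1+\gamma/2)u^2/2-\log\cosh(u+h_i).$$
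We have $\gamma/2\le\psi_i''\le2$ and $|\psi_i'(0)|\le1$. Since $\log\cosh u=\soft(2u)-u-\log2$ and $\soft''\le1/4$, Lemma~\ref{lem:soft} gives, for $r\ge1$,
$$|\psi_i^{(r+2)}|\le18^r\,r!\le(36/\gamma)^r\,r!\,\psi_i''.$$
So $\phi_i(t)=\psi_i(\gamma t/36)$ is tame. After the substitution $g=Q^{-1/2}x$, the exponent is minus a $(\Lambda,R)$-potential with $a_i=(36/\gamma)Q^{-1/2}v_i$, $\Lambda=O(\gamma^{-3/2})$ and $R=(2n/(\gamma\eps))^{O(1)}$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\end{document}
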